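\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newenvironment{pf}{\noindent{\bf Proof\,:} }{\hfill$\Box$\bigskip}

\begin{document}

\title{Uniform decay for the Vlasov-Poisson system\\ with radiation damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the two-species Vlasov-Poisson system with the damping term of Kunze
and Rendall, for arbitrary smooth data of compact support. We prove that the
particle velocities stay bounded and converge uniformly at the rate
$t^{-1/14}$, and that in the supremum norm the densities are $O(t^{-3/14})$ and
the field is $O(t^{-8/15})$. In a cubic time mean the field is $O(t^{-5/7})$,
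which extends the known $L^p$-rate from $p\le\frac{15}{4}$ to all $p\le\infty$.
These rates are new also without damping and for a single species. The main
tool is an estimate showing that the energy of the field and of the slow
particles cannot keep up with a fast particle.
\end{abstract}


\section{Introduction and main results}

A finite cloud of collisionless plasma in empty space is expected to disperse,
with every particle settling to a constant velocity. For large data the known
dispersive identities confirm this only on average. They do not rule out that a
few particles are accelerated again and again, and so they say little about the
density or the field at a given point. In this paper we prove pointwise
statements, for a plasma which contains charges of both signs and loses energy
by dipole radiation.

The model is the Vlasov-Poisson system with damping (VPD) of Kunze and Rendall
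\cite{KR}. The phase space densities $f^\pm(t,x,v)$, with $x,v\in\R^3$, satisfy
\begin{gather*}
 \partial_tf^\pm+(v\pm\eps D^{[2]}(t))\cdot\nabla_xf^\pm
 \pm\nabla U\cdot\nabla_vf^\pm=0,\\
 U=-\frac1{|x|}\ast(\rho^+-\rho^-),\quad \rho^\pm=\int f^\pm\,dv,\quad
 D^{[2]}=\int(\rho^++\rho^-)\nabla U\,dx .
\end{gather*}
We fix $\eps\in[0,1]$ and data
\begin{equation}\label{data}
 f^\pm(0)=f_0^\pm\in C_0^\infty(\R^3\times\R^3),\qquad f_0^\pm\ge0 .
\end{equation}
For $\eps=0$ this is the usual system with two species. For $f_0^-=0$ one has
$D^{[2]}=0$, and (VPD) is the repulsive system with one species.

By \cite[Thms.~1 and 2, Lemma 1]{KR} there is a unique global $C^1$-solution,
it is transported by volume-preserving flows, and for $t\ge1$
\begin{gather}
 \iint\Big|v-\frac xt\Big|^2(f^++f^-)\,dx\,dv+\|\nabla U(t)\|_2^2\le Ct^{-1},
 \qquad |D^{[2]}(t)|\le Ct^{-8/7},\label{known}\\
 \|\rho^\pm(t)\|_p\le Ct^{-\frac{3(p-1)}{2p}}\quad(1\le p\le\tfrac53),\qquad
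 \|\nabla U(t)\|_p\le Ct^{-\frac{5p-3}{7p}}\quad(2\le p\le\tfrac{15}4).
 \label{known-p}
\end{gather}
Without damping these facts go back to \cite{pfaff,LP,schaeffer} and
\cite{IR,perthame}. Later work on (VPD) includes a small data theory \cite{CZ}
and a sublinear bound on the growth of the velocities \cite{MZ}.

More is known for one species. There the bound $Ct^{2/3}$ of Rein \cite{rein}
on the largest velocity was lowered, up to logarithms, to $Ct^{6/25}$ in
\cite{pallard}, to $Ct^{2/15}$ in \cite{CL}, and to $Ct^{2/21}$ in \cite{W1}.
The closest result to ours is the recent theorem of Wang \cite{W3} that the
velocities are bounded. He proves $|v-x/t|\le C(1+\ln t)^{-3/2}$ on the
support, without pursuing a sharper rate. By interpolation this gives
logarithmic decay of $\|\rho(t)\|_\infty$ and
$\|\nabla U(t)\|_\infty\le Ct^{-1/3}(1+\ln t)^{-2}$. For two species we know of
no uniform bound on the velocities of large solutions, even if $\eps=0$.

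Our first result gives algebraic decay in all the norms which lie beyond the
ranges in (\ref{known-p}).

\begin{theorem}\label{main}
Assume (\ref{data}). Then the solution of (VPD) obeys the following bounds for
$t\in[1,\infty[$.
\begin{itemize}
\item[(a)] $|v-x/t|\le Ct^{-1/14}$ for $(x,v)\in{\rm supp}\,f^\pm(t)$;
\item[(b)] $\|\rho^\pm(t)\|_p\le Ct^{-\frac9{20}-\frac1{4p}}$ for
 $p\in[\frac53,7]$, and $\|\rho^\pm(t)\|_\infty\le Ct^{-3/14}$;
\item[(c)] $\|\nabla U(t)\|_p\le Ct^{-\frac8{15}-\frac1{4p}}$ for
 $p\in[\frac{15}4,\infty]$.
\end{itemize}
In particular, the velocity support is bounded uniformly in time, and every
characteristic $(X,V)$ starting in the support has a limiting velocity
$V_\infty$, with $|V(t)-V_\infty|+|X(t)/t-V_\infty|\le Ct^{-1/14}$.
\end{theorem}

After averaging in time, the formula for the field in (\ref{known-p}) holds
with no upper restriction on $p$.

\begin{theorem}\label{mean}
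Assume (\ref{data}). Then for $t\in[1,\infty[$ and all $p\in[2,\infty]$
\[ \bigg(\frac1t\int_t^{2t}\|\nabla U(s)\|_p^3\,ds\bigg)^{1/3}
   \le Ct^{-\frac57+\frac3{7p}} . \]
\end{theorem}

The proofs are given in sections \ref{sec-main} and \ref{sec-mean}. Two
technical lemmas are deferred to section \ref{sec-tech}.

\begin{remark}{\rm
(a) One would like to prove $\|\rho^\pm(t)\|_\infty\le Ct^{-3}$ and
$\|\nabla U(t)\|_\infty\le Ct^{-2}$, the rates known for small data \cite{BD}.
We neither prove nor disprove this. Nor do we improve the bound on $D^{[2]}$ in
(\ref{known}), so the rate $t^{-3/2}$ suggested in \cite[Remark 3]{KR} is left
open. The exponents in theorem \ref{main} are not claimed to be optimal.
\medskip

\noindent
(b) Several ingredients are due to others. The particle energy corrected by the
Coulomb potential is from \cite{W1}. Serre's inequality \cite{serre} was
applied to Vlasov-Poisson systems in \cite{serre2,W2,kat,W3}. Lemma
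\ref{passage} is a form of the passage estimate of \cite{pfaff,schaeffer},
close to the one in \cite{W3}. The plan of first bounding a corrected moment by
symmetrization, and then turning to a single characteristic, is also found in
\cite{W3}.
\medskip

\noindent
(c) The new ingredient is lemma \ref{energy}. The bound (\ref{known}) limits
the energy at each instant, but it allows the same energy to be handed on from
one group of slow particles to the next, and so to act repeatedly on a fast
particle. Lemma \ref{energy} limits this by local conservation of energy. It
leads to a closed recursion for the force on the fast particles (lemma
\ref{gamma}).}
\end{remark}

\noindent
{\bf Notation.} Constants $C,C_0,\ldots$ depend only on $f_0^\pm$ and $\eps$.
We write $\|\cdot\|_p$ for the $L^p$-norm in $x$. A number is called dyadic if
it is an integer power of $2$, and sums over $\mu,\nu,r,\ell$ run over dyadic
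values unless stated otherwise. The supports are compact on bounded time
intervals, which justifies the differentiations below.


\section{Proof of theorem \ref{main}}\label{sec-main}

We work on one interval $[t_0,2t_0]$ at a time. Throughout, $t_0$ is
sufficiently large, and no constant depends on $t_0$.

\subsection{Rescaling}

Let $\xi(t)=\eps\int_t^\infty D^{[2]}(s)\,ds$, so that $|\xi(t)|\le Ct^{-1/7}$.
Along the characteristics of $f^\pm$ the quantity $z^\pm=tv-x\mp\xi(t)$ has
derivative $\pm t\nabla U$. With $\lambda=t_0^{1/7}$ we make the
pseudo-conformal change of variables
\[ t'=\lambda^4(1-t_0/t),\qquad x'=\lambda^6x/t,\qquad v'=\lambda^{-5}z^\pm, \]
keeping the values of $f^\pm$. Then $t'\in I=[0,T]$ with $T=\lambda^4/2$. We
have $dx'dv'=\lambda^3dx\,dv$, and the Coulomb field of the new densities is
$E=\lambda^{-9}t^2\nabla U$. Put $\kappa=t/t_0$ and
$b=\lambda^{-5}(\xi+\eps tD^{[2]})$. Dropping the primes, we obtain
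\begin{equation}\label{sys}
 \partial_tf^\pm+(v\pm b(t))\cdot\nabla_xf^\pm\pm\kappa(t)E\cdot\nabla_vf^\pm=0,
 \qquad E=-\nabla\phi,\quad\phi=\frac1{|x|}\ast\rho,
\end{equation}
where $\rho=\int(f^+-f^-)\,dv$. With $f=f^++f^-$ it follows from (\ref{known})
that on $I$
\begin{equation}\label{bds}
\begin{gathered}
 f\le C,\qquad\iint|v|^2f\,dx\,dv+\|E\|_2^2\le C,\qquad
 \iint f\,dx\,dv\le CT^{3/4},\\
 1\le\kappa\le2,\qquad|\dot\kappa|\le2T^{-1},\qquad|b|\le CT^{-3/2}.
\end{gathered}
\end{equation}
The damping survives only in the drift $b$, which is never differentiated. We
use the new variables from now on, unless the original ones are named.

Let $Q(t)$ be the largest $|v|$ on ${\rm supp}\,f(t)$, let
$M(t)=\iint|v|^{18}f\,dx\,dv$, and let $\bar Q,\bar M$ be their maxima on $I$.

\begin{lemma}\label{iterate}
Let $\alpha\ge\frac38$. If $\bar Q\le\max\{\frac32Q(0),CT^\alpha\}$ for all
large $t_0$, then $\bar Q\le CT^\alpha$. If $\bar M\le\max\{2M(0),T^{19/5}\}$
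for all large $t_0$, then $\bar M\le CT^{19/5}$.
\end{lemma}
\begin{pf}
In the original variables $P=\lambda^5Q$ is the maximum of $|z^\pm|$ on the
supports, and does not depend on $t_0$. The hypothesis reads
$\sup_{[t_0,2t_0]}P\le\max\{\frac32P(t_0),Ct_0^{(5+4\alpha)/7}\}$. Since
$\frac32<2^{13/14}$, repeated doubling of $t_0$ gives
$P(t)\le Ct^{(5+4\alpha)/7}$. The same argument applies to
$\lambda^{87}M=\sum_\pm\iint|z^\pm|^{18}f^\pm\,dx\,dv$, with the power
$t^{73/5}$.
\end{pf}

For $\mu\ge0$ we define
\begin{gather*}
 n=\int f\,dv,\quad n_\mu=\int_{|v|\ge\mu}f\,dv,\quad\sigma=\int|v|f\,dv,\quad
 j=\int v(f^+-f^-)\,dv,\\
 F=\frac1{|x|^2}\ast n,\qquad W_\mu(t)=\iint_{|v|\ge\mu}|v|Ff\,dx\,dv .
\end{gather*}
Then $|E|\le F$ and $\partial_t\rho+{\rm div}(j+bn)=0$. By (\ref{bds}), lemma
\ref{interp}(a), and the Hardy-Littlewood-Sobolev inequality,
\begin{equation}\label{basic}
 \|n\|_{5/3}+\|\sigma\|_{5/4}+\|F\|_{15/4}+\|\phi\|_\infty\le C,\qquad
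 \int nF\,dx\le C\|n\|_{3/2}^2\le CT^{1/4}.
\end{equation}
For $\phi$ we used that $\|\phi\|_6\le C\|E\|_2$, and that $\phi(x)$ differs
from its mean over the unit ball about $x$ by at most $C\|n\|_{5/3}$.

We call $L\in[1,\infty]$ {\em admissible} if $\bar M\le CL^{16}$; thus
$L=\infty$ is always admissible. For such $L$ and $\mu>0$,
\begin{equation}\label{tail}
 \iint_{|v|\ge\mu}|v|f\,dx\,dv\le C\mu N_\mu,\qquad\mbox{where}\quad
 N_\mu=\mu^{-2}\min\{1,L/\mu\}^{16}.
\end{equation}
Note that $N_{\mu/2}\le CN_\mu$ and that $\mu^2N_\mu\le1$ is nonincreasing.
Below, $L$ is any admissible number, and the constants do not depend on it. The
mean of a function $h$ over $I$ is written $\av h$.

\subsection{A space-time bound for the density}

We use the following theorem of Serre \cite[Thm.~2.3]{serre}. Let $\Lambda$ be
a bounded, compactly supported field of positive semidefinite symmetric
$4\times4$ matrices on $\R^4$, whose row-wise divergence is a measure of finite
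total mass $\|{\rm Div}\,\Lambda\|$. Then
\begin{equation}\label{ci}
 \int_{\R^4}(\det\Lambda)^{1/3}\le C\,\|{\rm Div}\,\Lambda\|^{4/3}.
\end{equation}

\begin{lemma}\label{L2}
Let $S_\mu=\av{\|n_\mu\|_2^2}$. For $\mu\ge1$ we have
\[ S_\mu\le CN_\mu^{1/3}\Big(\frac{\mu N_\mu}T+\av{\int Fn_{\mu/2}\,dx}\Big). \]
\end{lemma}
\begin{pf}
We treat each species separately. A time-dependent translation in $x$ then
removes $b$ and does not change the $L^2$-norm. Fix a smooth function $\beta$
with $0\le\beta\le1$, $\beta(v)=0$ for $|v|\le\frac12$, and $\beta(v)=1$ for
$|v|\ge1$. Let $h=\beta(v/\mu)f^\pm$. For an interval $J\subset I$ consider
\[ \Lambda={\bf1}_J(t)\int(\mu,v)\otimes(\mu,v)\,h\,dv \]
as a function of $(\mu t,x)\in\R^4$. The $v$-derivative of
$(\mu,v)\beta(v/\mu)$ is bounded. Hence (\ref{sys}), together with (\ref{tail})
at the endpoints of $J$, gives
\[ \|{\rm Div}\,\Lambda\|\le C\mu\Big(\mu N_\mu+\int_J\int Fn_{\mu/2}\,dx\,dt\Big). \]
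For $t\in J$ let $m=\int h\,dv$, let $u$ be the mean velocity of $h$, and let
$\Pi=\int(v-u)\otimes(v-u)h\,dv$. Then $\det\Lambda=\mu^2m\det\Pi$. If $m>0$, a
volume-preserving affine change of $v$ makes $u=0$ and $\Pi$ a multiple of the
identity, so lemma \ref{interp}(a) yields $m^5\le C\det\Pi$. Now (\ref{ci})
implies
\[ \int_J\int m^2\,dx\,dt\le C\mu^{-1/3}
   \Big(\mu N_\mu+\int_J\int Fn_{\mu/2}\,dx\,dt\Big)^{4/3}. \]
Divide $I$ into at most $1+(\mu N_\mu)^{-1}\int_I\int Fn_{\mu/2}$ intervals $J$
with $\int_J\int Fn_{\mu/2}\le\mu N_\mu$. Each contributes at most
$C\mu N_\mu^{4/3}$.
\end{pf}

The particles with $\mu\le|v|<2\mu$ have density at most
$\min\{C\mu^3,n_\mu\}$, and the density of those with $|v|<1$ is bounded in
$L^{5/3}\cap L^\infty$. Thus lemma \ref{interp}(b) gives
\begin{equation}\label{Fsup}
 \|F\|_\infty\le C+C\sum_{1\le\mu\le\bar Q}\mu\,\|n_\mu\|_2^{2/3}.
\end{equation}

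\begin{lemma}\label{rough}
We have $\bar Q\le CT^{11/8}$, $S_\mu\le C\mu^{-24/11}$ for dyadic $\mu\ge1$,
and
\[ \av{\|n\|_2^2}+\av{\|\sigma\|_2^2}+\av{W_0}\le C . \]
\end{lemma}
\begin{pf}
By (\ref{basic}) and interpolation between $L^1$ and $L^2$,
\[ \int Fn_{\mu/2}\,dx\le C\|n_{\mu/2}\|_{15/11}
   \le C\mu^{-14/15}\|n_{\mu/2}\|_2^{8/15}. \]
Lemma \ref{L2} with $L=\infty$ therefore yields
$S_\mu\le C\mu^{-5/3}T^{-1}+C\mu^{-8/5}S_{\mu/2}^{4/15}$. Let
$s_\mu=\mu^{-24/11}+\mu^{-5/3}T^{-1}$, and let $\Theta$ be the maximum of
$S_\mu/s_\mu$ over dyadic $\mu\ge1$. Since $\mu^{-8/5}\le s_\mu^{11/15}$ and
$S_{1/2}\le C+2S_1$, we get $\Theta\le C+C\Theta^{4/15}$. Hence
$S_\mu\le Cs_\mu$, and (\ref{Fsup}) shows
\[ \bar Q\le Q(0)+CT\big(1+\bar Q^{3/11}+T^{-1/3}\bar Q^{4/9}\big). \]
So $\bar Q\le\max\{\frac32Q(0),CT^{11/8}\}$, and lemma \ref{iterate} gives the
first claim. The second follows because $s_\mu\le C\mu^{-24/11}$ for
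$\mu\le CT^{11/8}$. Consequently $\sum_{\mu\ge1}\mu S_\mu^{1/2}\le C$, which
gives the $L^2$-bounds. Finally
$W_0\le\|F\|_{15/4}\|\sigma\|_{15/11}\le C(\|\sigma\|_{5/4}+\|\sigma\|_2)$.
\end{pf}

\subsection{Estimates along a fast characteristic}

Fix a characteristic $(X,V)$ of (\ref{sys}), of either sign, a closed interval
$J\subset I$, and a real number $\mu\ge1$. Let $B_r$ be the ball of radius $r$
about $X(t)$, and put
\begin{gather*}
 J_0=\{t\in J:\mu\le|V|\le2\mu\},\qquad J_1=\{t\in J:\mu/2\le|V|\le4\mu\},\\
 A=\#(J_1\cap\partial J)+\int_{J_1}\Big(\frac{F(t,X)}\mu+\frac1T\Big)dt .
\end{gather*}
If $\theta$ is a fixed smooth function supported in $\{\frac12<|v|<4\}$ and $H$
is Lipschitz, then integration by parts gives
\begin{equation}\label{parts}
 \Big|\int_J\theta(V/\mu)\,\dot H\,dt\Big|\le CA\sup_{J_1}|H| .
\end{equation}
The first estimate rests on the balance of momentum.

\begin{lemma}\label{passage}
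For $\frac1{32}\le\nu\le\mu$ and $r>0$ we have
\[ \int_{J_0}\int_{B_r}\int_{|v|\ge\nu}|v-V|^2f\,dv\,dx\,dt
 \le Cr\Big(\mu N_\nu A+\int_{J_1}\big(\mu\nu^{-2}W_{\nu/2}+T^{-3}\big)dt\Big). \]
\end{lemma}
\begin{pf}
Let $a(x)=x(|x|^2+r^2)^{-1/2}$. The symmetric matrix $Da$ satisfies
$0\le Da\le|x|^{-1}$ everywhere and $Da\ge(3r)^{-1}$ for $|x|\le r$. With
$\beta$ as in lemma \ref{L2} and $u=v-V$ put
\[ H=\iint\beta(v/\nu)\,u\cdot a(x-X)\,f\,dx\,dv . \]
On $J_1$ we have $|H|\le C\mu N_\nu$ and $|D_v(\beta(v/\nu)u)|\le C\mu/\nu$.
The relative position $x-X$ moves with velocity $u+\delta$, where
$|\delta|\le2|b|$, and
$u\cdot Da\,(u+\delta)\ge\frac12u\cdot Da\,u-\frac12\delta\cdot Da\,\delta$.
Therefore on $J_1$
\begin{align*}
 \dot H\ge{}&\frac1{6r}\int_{B_r}\int_{|v|\ge\nu}|u|^2f\,dv\,dx
 -C|b|^2\big\||x|^{-1}\ast n_{\nu/2}\big\|_\infty\\
 &-\frac{C\mu}\nu\int Fn_{\nu/2}\,dx-CN_\nu F(t,X).
\end{align*}
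The second term is $O(T^{-3})$, as $n_{\nu/2}$ is bounded in
$L^1\cap L^{5/3}$. Also $\int Fn_{\nu/2}\le2W_{\nu/2}/\nu$. Now apply
(\ref{parts}) with $0\le\theta\le1$ and $\theta=1$ on $\{1\le|v|\le2\}$.
\end{pf}

The second estimate rests on the balance of energy. Its point is that the
forces on the slow particles do not appear on the right-hand side.

\begin{lemma}\label{energy}
There is $C_0\ge64$ such that for $\mu\ge C_0T^{1/16}$ and $r>0$
\[ \int_{J_0}\int_{B_r}\int_{|v|\le\mu/32}|v|^2f\,dv\,dx\,dt
   \le\frac{Cr}\mu\Big(A+\int_{J_1}W_{\mu/32}\,dt\Big). \]
With $W_0$ in place of $W_{\mu/32}$ this holds for all $\mu\ge1$.
\end{lemma}
\begin{pf}
Let $\omega$ be one of the six signed coordinate unit vectors. Choose
$0\le\theta\le1$ supported in $\{\frac12<|v|<4,\ v\cdot\omega>\frac14\}$ and
equal to $1$ on $\{1\le|v|\le2,\ v\cdot\omega\ge\frac12\}$. The latter six sets
cover $\{1\le|v|\le2\}$. Choose a smooth $q\ge0$ with $q(v)=\frac12|v|^2$ for
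$|v|\le\mu/32$, $q(v)=0$ for $|v|\ge\mu/16$, and $|\nabla q|\le C|v|$. Define
\begin{gather*}
 e=\int qf\,dv+\frac\kappa{8\pi}|E|^2,\qquad
 \Sigma_r=\{x:|(x-X(t))\cdot\omega|\le r\},\\
 K=\sup_{r>0}\frac1r\int_J\theta(V/\mu)\int_{\Sigma_r}e\,dx\,dt .
\end{gather*}
Since $B_r\subset\Sigma_r$, it suffices to estimate $K$. Note that $K<\infty$,
because $e$ is bounded and decays like $|x|^{-4}$.

Let $\chi$ equal $(x-X)\cdot\omega/r$ on $\Sigma_r$, extended continuously by
$\pm1$ outside. Then $H=\int\chi e\,dx$ satisfies $|H|\le C$. Let
$\PP=\nabla\Delta^{-1}{\rm div}$ be the orthogonal projection onto gradients in
$L^2$, so that $\partial_tE=-4\pi\PP(j+bn)$. We find
\begin{align*}
 \dot H&=-\frac{\dot X\cdot\omega}r\int_{\Sigma_r}e\,dx
 +\frac1r\sum_\pm\int_{\Sigma_r}\int\omega\cdot(v\pm b)\,qf^\pm\,dv\,dx+R,\\
 R&=\kappa\iint\chi E\cdot\nabla q\,(f^+-f^-)\,dx\,dv
 -\kappa\int\PP(\chi E)\cdot(j+bn)\,dx+\frac{\dot\kappa}{8\pi}\int\chi|E|^2dx .
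\end{align*}
If $\theta(V/\mu)\ne0$, then $\dot X\cdot\omega\ge\mu/4-|b|$, whereas
$|v|\le\mu/16$ on ${\rm supp}\,q$. Hence at such times
\begin{equation}\label{Hdot}
 \dot H\le-\frac\mu{8r}\int_{\Sigma_r}e\,dx+R .
\end{equation}
Let $j_s$ be the part of $j$ coming from $|v|\le\mu/32$. Lemma \ref{image}
gives $|\PP(\chi E)|\le4F$. Thus, by (\ref{bds}) and (\ref{basic}),
\[ |R|\le2|R_s|+C(W_{\mu/32}+T^{-1}),\qquad
   R_s=\int j_s\cdot\big(\chi E-\PP(\chi E)\big)\,dx . \]
The bound $|R_s|\le5W_0$, with (\ref{Hdot}) and (\ref{parts}), proves the last
assertion.

For the first assertion we use that $E=\PP E$. So $R_s$ contains a commutator,
and
\[ |R_s|\le C\iint\frac{|\chi(x)-\chi(y)|}{|x-y|^3}\,|j_s(x)|\,|E(y)|\,dx\,dy . \]
Consider the region $\ell\le|x-y|<2\ell$. There
$|\chi(x)-\chi(y)|\le2\min\{1,\ell/r\}$, and the difference vanishes unless
$x,y\in\Sigma_{r+2\ell}$. By (\ref{bds}) and (\ref{basic}), the integral of $n$
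over any ball of radius $2\ell$ is at most
$m_\ell=C\min\{\ell^{6/5},T^{3/4}\}$. We have $|j_s|^2\le2ne$, and we apply the
Cauchy-Schwarz inequality to the factors $e(x)^{1/2}$ and $n(x)^{1/2}|E(y)|$.
This gives
\[ |R_s|\le C\sum_\ell\min\{1,\ell/r\}\Big(\frac{m_\ell}{\ell^3}\Big)^{1/2}
   \int_{\Sigma_{r+2\ell}}e\,dx . \]
Since $(r+2\ell)\min\{1,\ell/r\}\le3\ell$, it follows that
\[ \int_J\theta(V/\mu)|R_s|\,dt\le CK\sum_\ell\Big(\frac{m_\ell}\ell\Big)^{1/2}
   \le CKT^{1/16}; \]
the sum is geometric on both sides of $\ell=T^{5/8}$. Now (\ref{Hdot}) and
(\ref{parts}) give, after taking the supremum over $r$,
\[ \frac\mu8K\le C\Big(A+\int_{J_1}W_{\mu/32}\,dt\Big)+CKT^{1/16}. \]
For large $C_0$ the last term can be absorbed.
\end{pf}

\subsection{The mean force on fast particles}

Let $d(v,w)=\min\{|w|,|v-w|\}$ and
\[ G(t,x,v)=\iint\frac{d(v,w)}{|x-y|^2}\,f(t,y,w)\,dy\,dw . \]
For dyadic $\mu\ge1$ we write $\iint_\mu$ for the integral in $(x,v)$ over
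$\{\mu\le|v|<2\mu\}$, and we define
\[ Y_\mu=\av{\iint_\mu Ff},\qquad Z_\mu=\av{\iint_\mu Gf},\qquad
   \Gamma_\mu=\frac1T+\sum_{\nu\ge\mu}\frac{Y_\nu}{\nu N_\nu}. \]
One may think of $\Gamma_\mu$ as the rate at which particles of speed at least
$\mu$ are deflected. Since $\nu^2N_\nu$ is nonincreasing,
\begin{equation}\label{WG}
 \av{W_\mu}\le2\mu^2N_\mu\Gamma_\mu,\qquad
 \av{\int Fn_\mu\,dx}\le\mu N_\mu\Gamma_\mu .
\end{equation}

\begin{lemma}\label{force}
For dyadic $\mu\ge C_0T^{1/16}$ and $\gamma=\Gamma_{\mu/64}$ we have
\[ Y_\mu\le CN_\mu^{5/6}(\gamma/\mu)^{1/2}S_\mu^{1/12},\qquad
   Z_\mu\le CN_\mu^{5/8}(\gamma/\mu)^{1/2}S_\mu^{3/16}. \]
With $L=\infty$ and $\gamma=1$ these bounds hold for all dyadic $\mu\ge1$.
\end{lemma}
\begin{pf}
We may assume $\mu\le\bar Q$, so that $T^{-3}\le C(\mu T)^{-1}$ by lemma
\ref{rough}. Put
\[ k_r(t,x,v)=\int_{|y-x|\le r}\int d(v,w)^2f(t,y,w)\,dw\,dy . \]
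Lemma \ref{passage} with $\nu=\mu/32$ and lemma \ref{energy}, both with $J=I$,
give
\[ \int_{J_0}k_r(t,X,V)\,dt\le\frac{Cr}\mu\Big(A+\int_{J_1}W\,dt\Big), \]
where $W=W_{\mu/64}$ in the first case and $W=W_0$ in the second. We integrate
over all characteristics, with the weights $f^\pm(0)\,dx\,dv$. The integral of
the bracket is at most
\[ CN_\mu(1+T\av W)+\frac T\mu\av{\int Fn_{\mu/2}\,dx}\le CTN_\mu\gamma . \]
Here we used (\ref{WG}) in the first case, and $\int Fn_{\mu/2}\le2W_0/\mu$
with lemma \ref{rough} in the second. Thus
\begin{equation}\label{kr}
 \av{\iint_\mu k_rf}\le CrN_\mu\gamma/\mu,\qquad r>0 .
\end{equation}

Let $i=0$ in the case of $Y_\mu$ and $i=1$ in the case of $Z_\mu$. Lemma
\ref{interp}(a) and H\"older's inequality imply
\[ \int_{|y-x|\le r}\int d(v,w)^if\,dw\,dy\le Cr^{3(2-i)/5}k_r^{(3+i)/5}. \]
By (\ref{kr}) and H\"older's inequality again, the region $r/2\le|x-y|\le r$
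contributes at most
\[ Cr^{-(1+2i)/5}N_\mu(\gamma/\mu)^{(3+i)/5}. \]
Summing a geometric series, we get the same bound for the region $|x-y|\ge r$.
The region $|x-y|\le r$ contributes at most $CrS_\mu^{1/2}$, by Young's
inequality, $d\le|w|$, and the $L^2$-bounds on $n$ and $\sigma$ in lemma
\ref{rough}. Minimizing over $r$ proves the claim.
\end{pf}

\begin{lemma}\label{gamma}
For dyadic $\mu\ge T^{1/8}$ we have
\[ \Gamma_\mu\le C\big(T^{-1}+\min\{\mu,L\}^{-47/15}\big),\qquad
   Z_\mu\le CN_\mu^{7/8}\mu^{-5/16}\,\Gamma_{\mu/64}^{11/16}. \]
\end{lemma}
\begin{pf}
Lemma \ref{L2} and (\ref{WG}) give $S_\mu\le C\mu N_\mu^{4/3}\Gamma_{\mu/64}$.
We insert this in lemma \ref{force}. For $\mu\ge C_0T^{1/16}$ we obtain the
bound on $Z_\mu$, and also
\[ \frac{Y_\mu}{\mu N_\mu}\le Cg_\mu^{5/12}\,\Gamma_{\mu/64}^{7/12},\qquad
   g_\mu=N_\mu^{-2/15}\mu^{-17/5}=\mu^{-1}\min\{\mu,L\}^{-32/15}. \]
As $g_{2\mu}\le g_\mu/2$ and $\Gamma_\mu$ is nonincreasing, summation yields
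the recursion
\[ \Gamma_\mu\le T^{-1}+Cg_\mu^{5/12}\,\Gamma_{\mu/64}^{7/12}. \]
Since $g_{\mu/64}\le Cg_\mu$, the numbers $h_\mu=1+\Gamma_\mu/(T^{-1}+g_\mu)$
satisfy $h_\mu\le C_1h_{\mu/64}^{7/12}$ for $\mu\ge C_0T^{1/16}$, with
$C_1\ge1$. Moreover $h_\mu\le T^C$ for all $\mu\ge1$. Indeed, for $\nu\ge1$ we
have $N_\nu\ge\nu^{-18}$ and $Y_\nu\le\av{W_0}\le C$, while $Y_\nu=0$ for
$\nu>CT^{11/8}$. Starting from $\mu\ge T^{1/8}$, we can use the recursion
$l\ge C^{-1}\ln T$ times. Hence
\[ \ln h_\mu\le\tfrac{12}5\ln C_1+C(7/12)^l\ln T\le C . \]
It remains to note that $g_\mu\le\min\{\mu,L\}^{-47/15}$.
\end{pf}

\subsection{A bound on a higher moment}

Put $\psi(t,x)=\int\frac{x-y}{|x-y|^3}\cdot j(t,y)\,dy$. The continuity
equation gives $|\partial_t\phi-\psi|\le|b|F$. Since $\phi$ is bounded, along a
characteristic of $f^\pm$ we get
\begin{equation}\label{corr}
 \frac d{dt}\Big(\frac12|V|^2\pm\kappa\phi(t,X)\Big)
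 =\pm\kappa\psi(t,X)+O\big(T^{-1}+T^{-3/2}F(t,X)\big).
\end{equation}
This is the counterpart of the identity in \cite{W1}.

\begin{lemma}\label{moment}
We have $\bar M\le CT^{19/5}$.
\end{lemma}
\begin{pf}
We choose the admissible number $L$ given by $L^{16}=\max\{\bar M,T^{19/5}\}$.
Multiplying (\ref{corr}) by $18|V|^{16}$ and using $T^{-3/2}\bar Q\le C$, we
obtain on the support
\[ \frac d{dt}\big(|V|^{18}\pm18\kappa|V|^{16}\phi\big)
   =\pm18\kappa|V|^{16}\psi+O\big(T^{-1}|V|^{16}+|V|^{15}F\big). \]
We integrate this over all characteristics. With $\tilde f=f^+-f^-$, exchanging
$(x,v)$ and $(y,w)$ shows that $\iint|v|^{16}\psi\tilde f\,dx\,dv$ equals
\[ \int_{|w|\le|v|}\big(|v|^{16}w-|w|^{16}v\big)\cdot\frac{x-y}{|x-y|^3}\,
   \tilde f(x,v)\tilde f(y,w)\,dx\,dv\,dy\,dw . \]
For $|w|\le|v|$ the vector in parentheses has length at most $2|v|^{16}|w|$,
and also at most $17|v|^{16}|v-w|$. So the integral is bounded in modulus by
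$17\iint|v|^{16}Gf$. H\"older's inequality gives
$\iint|v|^{16}f\le CM^{7/8}\le CL^{14}$. Altogether,
\begin{equation}\label{Mineq}
 \bar M\le M(0)+CL^{14}+CT\av{\iint\big(|v|^{16}G+|v|^{15}F\big)f\,dx\,dv}.
\end{equation}

The velocities $|v|\le2T^{1/6}$ contribute at most
$CT^{8/3}\av{W_0}\le CT^{8/3}$ to the mean, because
$\iint Gf\le\int\sigma F=W_0$. For dyadic $\mu\ge T^{1/6}$ write $s=\mu/L$ and
$\gamma_0=T^{-1}+L^{-47/15}$. Lemma \ref{gamma} gives
$\Gamma_{\mu/64}\le C\gamma_0\max\{1,s^{-47/15}\}$, and therefore
\begin{align*}
 \mu^{16}Z_\mu&\le CL^{16-33/16}\gamma_0^{11/16}\min\{s,s^{-1/16}\},\\
 \mu^{15}Y_\mu&\le\mu^{16}N_\mu\Gamma_\mu\le CL^{14}\gamma_0\min\{s,s^{-2}\}.
\end{align*}
Both bounds are summable in $\mu$. Since $L\ge T^{19/80}$, we have
$\gamma_0\le2T^{-893/1200}$, and hence
\[ TL^{-33/16}\gamma_0^{11/16}\le CT^{-7/4800},\quad
   TL^{-2}\gamma_0\le CT^{-1/5},\quad T^{11/3}\le T^{-2/15}L^{16}. \]
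For large $T$, (\ref{Mineq}) thus implies $\bar M\le M(0)+\frac12L^{16}$. It
follows that $\bar M\le\max\{2M(0),T^{19/5}\}$, and lemma \ref{iterate}
applies.
\end{pf}

\subsection{Proof of theorem \ref{main} (completed)}

\begin{lemma}\label{support}
We have $\bar Q\le CT^{3/8}$.
\end{lemma}
\begin{pf}
By lemma \ref{moment}, $L=T^{19/80}$ is admissible. Put $\nu_*=T^{1/4}$, so
that $(L/\nu_*)^{16}=T^{-1/5}$. As $\frac15+\frac{893}{1200}>\frac78$, lemma
\ref{gamma} and (\ref{WG}) give
\begin{equation}\label{tails}
 \nu^2N_\nu\le(\nu_*/\nu)^{16},\qquad
 \int_IW_\nu\,dt\le CT^{1/8}(\nu_*/\nu)^{16},\qquad\nu\ge\nu_*/2 .
\end{equation}
By monotonicity $\nu$ need not be dyadic here.

Let $\mu=\frac23\bar Q$. In view of lemma \ref{iterate} it suffices to show
$\mu\le CT^{3/8}$ under the assumptions $\mu>Q(0)$ and $\mu\ge T^{3/8}$. Then
there are a characteristic in the support and an interval $J$ on which $|V|$
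goes from $\mu$ to $\frac32\mu$ while staying between these values. Thus
$J_0=J_1=J$ and $A\le CB$, where
\[ B=T^{1/8}+\frac1\mu\int_JF(t,X)\,dt . \]
Up to a null set, the velocities in the support are covered by the classes
\begin{align*}
 \Omega_\nu&=\{\nu\le|v|<2\nu\},&&\nu=\mu/4,\ \mu/8,\ \ldots,\\
 \Omega_\nu'&=\{|v|\ge\mu/2,\ \nu\le|v-V(t)|<2\nu\},&&\nu=2\mu,\ \mu,\ \ldots .
\end{align*}
Let $m(t,r)$ be the mass of one such class in $B_r$. Then
\[ m(t,r)\le Cr^3\nu^3,\qquad\int_Jm(t,r)\,dt\le\frac{CrB'}{\mu\nu^2}, \]
where
\[ B'=\begin{cases}
 B&\mbox{for }\Omega_\nu\mbox{ with }\nu\le\nu_*,\\
 (\nu_*/\nu)^{16}B+\mu T^{-2}&\mbox{for }\Omega_\nu\mbox{ with }\nu>\nu_*,\\
 (\nu_*/\mu)^{16}B+\mu T^{-2}&\mbox{for }\Omega_\nu'.
 \end{cases} \]
All three cases use (\ref{tails}). The first follows from lemma \ref{energy},
as $2\nu_*\le\mu/32$. The second follows from lemma \ref{passage}, as
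$|v-V|\ge\mu/2$ on $\Omega_\nu$. The third follows from lemma \ref{passage}
with the cutoff at $\mu/2$.

Hence a class contributes to $\int_JF(t,X)\,dt$ at most
\[ C\sum_r\min\Big\{Tr\nu^3,\frac{B'}{r\mu\nu^2}\Big\}\le C(T\nu B'/\mu)^{1/2}. \]
Its contribution to $\int_J|\psi(t,X)|\,dt$ carries an additional factor
$2\nu$ for $\Omega_\nu$, and $2\mu$ for $\Omega_\nu'$. Summing over the
classes, we arrive at
\begin{align*}
 \int_JF(t,X)\,dt&\le C(T\nu_*B/\mu)^{1/2}+C(\mu/T)^{1/2},\\
 \int_J|\psi(t,X)|\,dt&\le C\nu_*(T\nu_*B/\mu)^{1/2}+C\mu(\mu/T)^{1/2}.
\end{align*}
Since $T\nu_*\mu^{-3}\le T^{1/8}$, the first line gives
$B\le CT^{1/8}+CT^{1/16}B^{1/2}$, that is, $B\le CT^{1/8}$. We now integrate
(\ref{corr}) over $J$ and use the second line, to get
\[ \tfrac58\mu^2\le CT^{3/4}+C\mu^{3/2}T^{-1/2}. \]
Thus $\mu\le CT^{3/8}$.
\end{pf}

We return to the original variables, where $v-x/t=(z^\pm\pm\xi)/t$. Lemma
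\ref{support} says that $|z^\pm|\le Ct^{13/14}$ on the support. This proves
(a), and (a) implies $\|\rho^\pm\|_\infty\le Ct^{-3/14}$. Lemmas \ref{moment}
and \ref{interp}(a) give
\[ \|\rho^\pm(t)\|_7^7\le C\iint\Big|v-\frac xt\Big|^{18}f^\pm\,dx\,dv
   \le Ct^{\frac{73}5-18}=Ct^{-17/5}. \]
Interpolation with $\|\rho^\pm\|_{5/3}\le Ct^{-3/5}$ completes (b). Lemma
\ref{interp}(b) with $p=\frac53$ and $q=7$ then gives
$\|\nabla U\|_\infty\le Ct^{-\frac9{20}-\frac1{12}}=Ct^{-8/15}$, and
interpolation with $\|\nabla U\|_{15/4}\le Ct^{-3/5}$ yields (c). Finally,
along a characteristic in the support,
\[ \frac d{dt}\frac Xt=\frac1t\Big(V-\frac Xt\pm\eps D^{[2]}\Big)=O(t^{-15/14}). \]
So $X/t$ is uniformly bounded and converges at the rate $t^{-1/14}$. By (a) the
same holds for $V$, with the same limit. This finishes the proof of theorem
\ref{main}.\hfill$\Box$


\section{Proof of theorem \ref{mean}}\label{sec-mean}

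We use the rescaled variables once more, now with $L=\infty$. By the last
assertion of lemma \ref{force} and by lemma \ref{rough}, for dyadic $\mu\ge1$
\[ Y_\mu\le C\mu^{-\frac53-\frac12-\frac2{11}}=C\mu^{-155/66}. \]
If $2\le\mu\le\bar Q$, then $T^{-1}\le C\mu^{-8/3}$ by lemma \ref{support}, and
lemma \ref{L2} gives
\[ S_\mu\le C\mu^{-2/3}\Big(\mu^{-11/3}+\sum_{\nu\ge\mu/2}Y_\nu\Big)
   \le C\mu^{-3-\frac1{66}}. \]
Also $S_1\le C$. From (\ref{Fsup}) and Minkowski's inequality we conclude
\[ \av{\|E\|_\infty^3}^{1/3}\le C+C\sum_{\mu\ge1}\mu S_\mu^{1/3}\le C . \]
Now $|\nabla U|\le t_0^{-5/7}|E|$ at corresponding points, and the normalized
time measures on $I$ and on $[t_0,2t_0]$ are comparable. This proves the case
$p=\infty$. The other cases follow from
$\|\nabla U\|_p\le\|\nabla U\|_2^{2/p}\|\nabla U\|_\infty^{1-2/p}$,
(\ref{known}), and H\"older's inequality in time.\hfill$\Box$


\section{Two technical lemmas}\label{sec-tech}

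\begin{lemma}\label{interp}
(a) Let $0\le h\le C$ on $\R^3$, and let $d\ge0$ be a function with
$|\{d\le s\}|\le Cs^3$ for all $s>0$. Then for $0\le i<k$
\[ \int d^ih\,dv\le C\Big(\int d^kh\,dv\Big)^{\frac{3+i}{3+k}}. \]
(b) Let $1\le p<3<q\le\infty$ and
$\frac13=\frac\alpha p+\frac{1-\alpha}q$. Then for any $h\in L^p\cap L^q$
\[ \big\||x|^{-2}\ast h\big\|_\infty\le C_{p,q}\|h\|_p^\alpha\|h\|_q^{1-\alpha}. \]
\end{lemma}
\begin{pf}
Both estimates are standard. In (a) the left-hand side is at most
$Cs^{3+i}+s^{i-k}\int d^kh\,dv$. In (b) it is at most
$C_{p,q}(s^{1-3/q}\|h\|_q+s^{1-3/p}\|h\|_p)$. Now minimize over $s>0$.
\end{pf}

\begin{lemma}\label{image}
For every half-space ${\cal H}\subset\R^3$ we have
$|\PP({\bf1}_{\cal H}E)|\le\frac32F$ almost everywhere. The function $\chi$ in
the proof of lemma \ref{energy} satisfies $|\PP(\chi E)|\le4F$.
\end{lemma}
\begin{pf}
We use image charges. Let ${\cal H}=\{x_1>0\}$, and let $x^*$ be the mirror
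image of $x$ in $\partial{\cal H}$. Write $\phi=\phi_1+\phi_2$, where
$\phi_1,\phi_2\in C^1$ are the potentials of the parts of $\rho$ inside and
outside ${\cal H}$. Let $u$ be the function with $u(x^*)=u(x)$ and
\[ u(x)=\tfrac12\big(\phi_2(x)-\phi_1(x^*)\big)\quad\mbox{for }x_1\ge0 . \]
It is continuous, it is harmonic off $\partial{\cal H}$, and $\partial_1u$
jumps by $\partial_1\phi$ across $\partial{\cal H}$. Hence
$\Delta(\phi_1+u)={\rm div}({\bf1}_{\cal H}\nabla\phi)$. Since
$\nabla(\phi_1+u)\in L^2$, this means
$\PP({\bf1}_{\cal H}E)=-\nabla(\phi_1+u)$. Clearly $|\nabla\phi_1|\le F$.
Moreover $|x^*-y|\ge|x-y|$ whenever $x$ and $y$ lie on the same side of
$\partial{\cal H}$, and so $|\nabla u|\le\frac12F$ on both sides. For the
second claim write $\chi=-1+\int_{-1}^1{\bf1}_{\{(x-X)\cdot\omega>sr\}}\,ds$.
\end{pf}


\end{document}
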